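# Steiner point removal with sublogarithmic distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every edge-weighted graph with $k$ terminals has a minor on the terminals that preserves all terminal distances up to a factor $O(\log k/\log\log\log k)$. The minor can be found in randomized polynomial time. The best previous bound was Filtser's $O(\log k)$, and it was open whether that bound is tight.

## 1. Introduction

Let $G=(V,E,w)$ be a connected graph with positive edge weights and shortest-path metric $d$, and let $T\subseteq V$ be a set of $k$ terminals. A *terminal partition* is a map $f:V\to T$ that fixes every terminal and has connected fibres. Contracting the fibres gives a minor $H$ on $T$, in which each edge $st$ gets weight $d(s,t)$. Then $d_H\ge d$ on $T$, and the *distortion* is $\max_{s\ne t}d_H(s,t)/d(s,t)$. The Steiner point removal problem asks how small the distortion can be made.

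**Previous results.** Gupta [11] achieved distortion 8 for trees. Chan, Xia, Konjevod and Richa [5] showed that this is tight and posed the general problem. For general graphs, Kamma, Krauthgamer and Nguyễn [13] proved the bound $O(\log^5k)$. Cheung [9] improved it to $O(\log^2k)$, and Filtser [10] to $O(\log k)$, the best upper bound before this paper. Constant distortion is known for proper minor-closed families [7].

Chen and Tan [8] proved a lower bound of $\Omega(\sqrt{\log k/\log\log k})$. Chandrasekaran, Chekuri, Chen and Zhu [6] recently raised it to $\Omega(\sqrt{\log k})$.

**New results.**

**Theorem 1.** Every instance with $k$ terminals has a terminal partition of distortion $O(\log k/\log\log\log k)$. It can be found in randomized polynomial time.

Let $S=V\setminus T$, which we may assume is nonempty. Put $D(v)=d(v,T)$ and $\Phi=\max_SD/\min_SD$. The lower-bound instances of [6, 8] have $\Phi=1$. For small $\Phi$ the same proof gives more.

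**Theorem 2.** There is an absolute constant $c_0>0$ such that, if $\Phi\le(\ln k)^{c_0}$, the distortion in Theorem 1 can be taken to be $O(\log k/\log\log k)$.

The gap to $\Omega(\sqrt{\log k})$ remains open, and we have not optimized constants.

**Outline.** We start from a Voronoi diagram with exponential random shifts of rate about $(\log n)/L$, where $n=\mathrm{poly}(k)$. Every short piece of a fixed shortest path then meets only $O(\log n/\log L)$ cells. Crossing a cell is cheap if its terminal is near, and expensive if its terminal is far.

We bypass the expensive cells with a sparse random set of short paths, called highways. This works for two cells if they come close in many separated places, or if they are well connected through other cells. Phase 1 eliminates the remaining pairs by inserting new Voronoi centres. A girth argument shows that the insertions stop. Phase 2 adds the highways, and we show that they interfere very little with any route.

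**Borrowed ideas.**

- Shifted Voronoi diagrams come from [15], and the use of memorylessness from [2, 13]. Jumping to the last visit of a cluster is as in [13].
- Measuring length relative to $D$ follows [10].
- Testing an edge by sampling, and counting failures by girth, comes from fault-tolerant spanners [4], which build on [1].
- Reading a sequence of deletions backwards as a greedy spanner is used for length-constrained expanders [12].
- Grouping insertions into blocks is the method of Bentley and Saxe [3].

## 2. Preliminaries

### 2.1 Size and parameters

We may assume $|V|=O(k^8)$, by the following variant of a reduction in [14]. Break ties between shortest paths consistently, so that two chosen paths are disjoint or meet in a subpath. A union of $j$ chosen paths then has $O(j^2)$ vertices of degree at least 3.

Take the union of the chosen paths between terminals. From each of its $O(k^4)$ vertices of degree at least 3, add the chosen path to a nearest terminal. Then suppress the nonterminals of degree 2. Terminal distances are unchanged. Every remaining nonterminal lies on an added path and so keeps its value of $D$. Hence $\Phi$ does not increase.

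A terminal partition of the reduced graph extends to $G$ without losing any edge of $H$. Assign each suppressed path to the part of one of its ends. Then assign the other vertices one at a time to the part of an assigned neighbour.

**Theorem 3.** There is an absolute constant $C_0$ with the following property. Let $n\ge|V|$, let $L\ge C_0$ be an integer, and suppose that
$$B:=\min\{e^L,L\Phi\}\le(\ln n)^{1/C_0}.$$
Then a terminal partition of distortion $O(\ln n/\ln L)$ can be found in randomized polynomial time.

Take $n=\mathrm{poly}(k)$, larger than a suitable constant. Theorem 1 follows with $L=\lfloor(\ln\ln n)/C_0\rfloor$. Theorem 2 follows with $c_0=1/(2C_0)$ and $L=\lfloor(\ln n)^{c_0}\rfloor$.

The rest of the paper proves Theorem 3. Set
$$K=\lceil n^{1/L}\rceil,\qquad N=K^{26},\qquad R=70,\qquad \lambda=2\ln K,\qquad m=\lceil 20\ln n/\ln L\rceil .$$
Constants in $O(\cdot)$ are absolute and independent of $C_0$, which is chosen last and sufficiently large. In particular $n$ is large, and we freely use
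$$L\le B,\qquad B^{O(1)}\le m,\qquad (\ln n)^{O(1)}\le K,\qquad K^{O(1)}\le n,\qquad e^{O(L)}\le n.$$

### 2.2 Relative lengths

For an edge $uv$ of $G[S]$, let $\ell(uv)=w(uv)/\min\{D(u),D(v)\}$. Let $\rho$ be the distance in $G[S]$ under $\ell$, possibly infinite. Since $D(u)\le(1+\ell(uv))D(v)$, the function $\ln D$ is 1-Lipschitz for $\rho$. So if a path of $\ell$-length at most 1 contains $x$, then $D\le eD(x)$ along it, and its weight is at most $eD(x)$.

We also use a directed graph. For each $v\in S$, fix a neighbour $\pi(v)$ on a shortest path from $v$ to $T$. The arc $\pi(v)\to v$ is *free* and has cost 0. Every other arc $u\to v$ between adjacent vertices of $S$ has cost $\ell(uv)$. There are no other arcs. Note that
$$D(u)\le e^{\gamma}D(v)\quad\text{for every arc }u\to v\text{ of cost }\gamma. \tag{1}$$

Let $c(t,v)$ be the least cost of a directed path from $t\in T$ to $v\in S$. Then $c(t,u)\le c(t,v)+\rho(u,v)$. Following $\pi$ from $v$ leads to a terminal $\tau(v)$ with $c(\tau(v),v)=0$.

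**Lemma 4.** A directed path of cost at most $\gamma$ from a terminal to $v\in S$ has weight at most $(1+2\gamma\min\{e^\gamma,\Phi\})D(v)$.

*Proof.* By (1), every vertex on the path has $D\le\min\{e^\gamma,\Phi\}D(v)$. So the non-free arcs have total weight $w'\le\gamma\min\{e^\gamma,\Phi\}D(v)$. Along a free arc, $D$ rises by exactly the weight of the arc. Along any other arc, it falls by at most the weight. Hence the free arcs have total weight at most $D(v)+w'$. ∎

### 2.3 Segments

Fix a shortest path for each pair of terminals $s,t$. If it has no interior terminal, cut its interior vertices greedily into maximal subpaths of $\ell$-length at most 1. Call these *segments*. There are at most $n^3$ segments in all.

A segment with first vertex $x$, together with the next edge, has weight at least $D(x)/2$. Otherwise all its vertices and the next vertex would have $D>D(x)/2$, and the segment could be extended. Summing over the segments of the $s$–$t$ path gives
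$$\sum D(x)\le 2d(s,t). \tag{2}$$

## 3. Phase 1: the Voronoi diagram

### 3.1 The process

We create *centres* $a=1,2,\dots$ in order. A centre has a terminal $t_a$ and a real *base* $\beta_a$. After these are chosen, we draw a fresh exponential variable $\xi_a$ of rate $\lambda$, and define the *shift* $\delta_a=\beta_a+\xi_a$. We write $d(a,b)$ for $d(t_a,t_b)$. For $v\in S$ let
$$g_a(v)=\delta_a-c(t_a,v),\qquad \varphi(v)=\max_a g_a(v),$$
where the maximum is over existing centres.

The *owner* of $v$ is the first centre attaining the maximum. The *cell* of $a$ is the set of vertices it owns. A vertex $v$ in the cell of $a$ is *far* if $c(t_a,v)\ge R$, and *near* otherwise.

We begin by creating one centre of base 0 for each terminal. From then on $\varphi$ is nonnegative and 1-Lipschitz for $\rho$. As centres are added, $\varphi$ only grows and existing cells only shrink.

**Links.** A *link* for centres $a<b$ is a path in $G[S]$ such that:

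- its $\ell$-length is at most 1;
- it goes from a far vertex $x$ in the cell of $a$, called its *start*, to a far vertex in the cell of $b$;
- $D(x)\le L^2d(a,b)$.

The unordered pair $ab$ is *live* if it has a link. Once both centres exist, their set of links only shrinks.

For a live pair, greedily choose links whose starts are at pairwise $\rho$-distance greater than 4. Stop when $N$ links have been chosen or none can be added. Call this family $\mathcal F(ab)$. The pair is *wide* if $|\mathcal F(ab)|=N$, and *narrow* otherwise.

**Blocks.** The number $\nu$ of centres will never exceed $n^2\le K^{2L}$. Write $\nu=\sum_i\nu_iK^i$ in base $K$. Cut $\{1,\dots,\nu\}$ into consecutive intervals of lengths $\nu_iK^i$, in decreasing order of $i$. These are the current *blocks*, and there are at most $2L+1$ of them.

For a given centre and a given $i$, a block of index $i$ containing that centre has a determined left end and at most $K$ possible right ends. So over the whole process each centre lies in at most $K(2L+1)\le K^2$ different blocks.

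**Chains.** A *chain* for a pair $ab$ is a sequence of pairs $a_1b_1,\dots,a_jb_j$ with $j\le2L$ such that:

- $d(a_i,b_i)\le2d(a,b)$ for all $i$;
- each of the *gaps* $d(a,a_1)$, $d(b_i,a_{i+1})$ and $d(b_j,b)$ is at most $d(a,b)/n$.

Let $ab$ be a live pair inside a current block $I$. Sample each live pair inside $I$ independently with probability $1/N$. Let $p(ab)$ be the probability that the sample contains a chain for $ab$. Call $ab$ *bad* if it is narrow and $p(ab)<1/2$. The proofs will use only that $p\le2/3$ for bad pairs, and that $p\ge1/3$ for the other narrow pairs inside a block.

**One step.** Choose a bad pair $ab$ and *eliminate* it as follows. For each start $x$ of a link in $\mathcal F(ab)$, create a centre with terminal $\tau(x)$ and base $\varphi(x)+9$. Here $\varphi$ is evaluated before the step.

The start $x'$ of any link for $ab$ is within $\rho$-distance 4 of such an $x$. The new centre has value at least $\varphi(x)+5>\varphi(x')$ at $x'$, so $x'$ leaves its old cell. Hence $ab$ is never live again.

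Both ends of a link are far, and $\varphi$ differs by at most 1 between them. So every base created in this step is at most
$$\min\{\delta_a,\delta_b\}-R+10. \tag{3}$$

Phase 1 stops when there is no bad pair, or after $Ln$ steps. It creates at most $k+NLn\le n^2$ centres.

### 3.2 Few pairs are eliminated

**Lemma 5.** In every run, for every block $I$ and every $A\subseteq I$, at most $NK^2|A|$ pairs inside $A$ are eliminated while $I$ is their block.

*Proof.* Fix the run. Let $E_j$ be the set of these pairs with $2^j\le d(a,b)<2^{j+1}$.

Let $Z=\{t_a:a\in A\}$ and $\varepsilon_j=2^j/(4n)$. Put $Z_j=Z$ for all sufficiently negative $j$. Inductively, let $Z_j$ be a maximal subset of $Z_{j-1}$ with pairwise distances greater than $\varepsilon_j$. Each centre of $A$ has a representative in $Z_j$ within distance $2\varepsilon_j$. Two centres with the same representative are therefore within distance $2^j/n$.

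Replacing centres by representatives turns $E_j$ into a loopless multigraph $M_j$. Let $y_j$ be the number of its non-isolated vertices.

*Bounding $\sum y_j$.* Let $\Delta=\lceil\log_2(32n)\rceil$. Neighbours in $M_j$ are at distance less than $2^{j+2}$, while points of $Z_{j+\Delta}$ are more than $2^{j+3}$ apart. So points of $Z_{j+\Delta}$ are non-adjacent in $M_j$ and have no common neighbours. Hence $y_j\le2|Z_j\setminus Z_{j+\Delta}|$, and $\sum_jy_j\le2\Delta|A|$.

*Bounding $|E_j|$.* Sample every pair inside $I$ independently with probability $1/N$. Call $ab\in E_j$ *clean* if it is sampled and has no chain among the other sampled pairs that were live just before $ab$ was eliminated. The two conditions are independent, and $ab$ was bad. So $ab$ is clean with probability at least $1/(3N)$.

Suppose the clean pairs contain a cycle of $M_j$ of length at most $2L$, possibly 2. Let $ab$ be the first pair on the cycle to be eliminated. At that time all centres of $I$ existed. The other pairs on the cycle were live later, so they were live then. They form a chain for $ab$, a contradiction.

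By the Moore bound, a graph with $y\le n$ vertices and girth greater than $2L$ has at most $y^{1+1/L}+y\le2Ky$ edges. Taking expectations gives $|E_j|\le6NKy_j$. Therefore $\sum_j|E_j|\le12\Delta NK|A|\le NK^2|A|$. ∎

**Lemma 6.** With probability at least $1-4/n$, all shifts are at most $2L$. In that case Phase 1 ends with no bad pair.

*Proof.* Let $W=\sum_aK^{\delta_a}$, summed over all centres ever created. Fix a block $I$. Apply Lemma 5 to $A=\{a\in I:K^{\delta_a}>z\}$ and integrate over $z>0$. This gives
$$\sum_{ab\text{ eliminated in }I}K^{\min\{\delta_a,\delta_b\}}\le NK^2\sum_{a\in I}K^{\delta_a}.$$
Each centre lies in at most $K^2$ blocks, and each step creates at most $N$ centres. So by (3),
$$\sum_aK^{\beta_a}\le k+N\cdot K^{10-R}\cdot NK^4W=k+K^{-4}W.$$

The existence and base of centre $a$ are decided before $\xi_a$ is drawn, and $\mathbb E K^{\xi_a}=2$. Hence
$$\mathbb EW=2\,\mathbb E\sum_aK^{\beta_a}\le2k+\tfrac12\,\mathbb EW.$$
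The expectation is finite, because there are at most $n^2$ centres and each base is 0 or at most an earlier shift. So $\mathbb EW\le4k$. By Markov's inequality, $W\le n^2\le K^{2L}$ with probability at least $1-4/n$.

In that event $0\le\varphi\le2L$ throughout. Each step raises $\varphi$ by at least 9 at some vertex, so there are fewer than $Ln$ steps. ∎

### 3.3 Few cells meet each segment

The centres are chosen adaptively. The next lemma allows for this.

**Lemma 7.** Fix a nonempty set $U\subseteq S$, a function $\theta:U\to\mathbb R$, and $\varepsilon>0$. Put $X_a=\max_{v\in U}(g_a(v)-\theta(v))$. The probability that at least $j$ centres have $X_a\ge0$, while none has $X_a\ge\varepsilon$, is at most $(1-e^{-\lambda\varepsilon})^j$.

*Proof.* The variable $X_a$ is $\xi_a$ plus a quantity determined before $\xi_a$ is drawn. By memorylessness, given the past and given $X_a\ge0$, we have $X_a\ge\varepsilon$ with probability at least $e^{-\lambda\varepsilon}$. Apply this successively to the first $j$ centres with $X_a\ge0$. ∎

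**Lemma 8.** With probability $1-O(1/n)$, the following hold at the end of Phase 1.

- **(A)** All shifts are at most $2L$, and there is no bad pair.
- **(B)** For each $z\in S$, at most $K^{11}$ centres satisfy $g_a(z)\ge\varphi(z)-4$.
- **(C)** Every segment meets at most $m$ cells.

*Proof.* Lemma 6 gives (A). We bound the probability that (A) holds and (B) or (C) fails.

For (B), fix $z$ and a possible value $i\in\{0,\dots,2L\}$ of $\lfloor\varphi(z)\rfloor$. Apply Lemma 7 with $U=\{z\}$, $\theta=i-4$ and $\varepsilon=5$. The failure probability is at most $(1-K^{-10})^{K^{11}}\le e^{-K}$. Take a union bound over $z$ and $i$.

For (C), fix a segment and place its vertices in $[0,1]$ according to $\ell$-length. Extend $\varphi$ to a 1-Lipschitz function $[0,1]\to[0,2L]$. Its *profile* is the sequence $z_i=\lfloor m\varphi(i/m)\rfloor$ for $0\le i\le m$. Consecutive terms differ by at most 1, so there are at most $(2Lm+1)3^m$ possible profiles.

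Fix a profile. For a vertex $v$ at a position in $[i/m,(i+1)/m)$, set $\theta(v)=(z_i-1)/m$. If $\varphi$ has this profile, then $0\le\varphi-\theta<3/m$ on the segment. So every centre whose cell meets the segment has $X_a\ge0$, and no centre has $X_a\ge3/m$.

By Lemma 7 and a union bound over profiles, the segment fails with probability at most $(2Lm+1)(9\lambda/m)^m$. Since $\lambda\le4(\ln n)/L$, we have $9\lambda/m\le2(\ln L)/L\le L^{-1/2}$. The probability is therefore at most $(2Lm+1)n^{-10}$. Take a union bound over segments. ∎

From now on, fix an outcome of Phase 1 satisfying (A)–(C). Cells, links and blocks refer to its final state.

### 3.4 The forest and the stops

For each terminal, fix an out-tree of least-cost directed paths. If $v$ is owned by $a$, its *parent* is its predecessor $u$ in the tree of $t_a$. Either $u=t_a$ or $u$ is also owned by $a$, because a centre that beats $a$ at $u$ would beat it at $v$.

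So the parent edges form a forest rooted at the terminals. Let $r(v)$ be the root of $v$. The forest path from $r(v)=t_a$ to $v$ has cost $\delta_a-\varphi(v)\le2L$. By Lemma 4, its weight is at most
$$B^{O(1)}D(v)\ \text{ in general},\qquad O(D(v))\ \text{ if }v\text{ is near}. \tag{4}$$
Fix a linear order on $V$ in which parents precede their children.

Define the *stops* $v_1,u_1,\dots,v_j,u_j$ of a segment as follows. Let $v_1$ be its first vertex.

- If $v_i$ is near, let $u_i$ be the last vertex of the segment in the same cell as $v_i$. Call this a *near jump*.
- If $v_i$ is far, let $u_i$ be the last far vertex of the segment whose owner is in the same block as the owner of $v_i$. Call this a *far jump*.

Let $v_{i+1}$ be the vertex after $u_i$, and continue to the end of the segment. No cell is used for two near jumps, and no block for two far jumps. So there are at most $m$ near jumps and at most $2L+1$ far jumps.

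## 4. Phase 2: highways

### 4.1 The partition

The *candidates* are the links in the families $\mathcal F(ab)$, over all live pairs $ab$ that lie inside a block. In each of $K$ independent rounds, select every candidate independently with probability $1/N$. A *highway* is a candidate selected at least once. So candidates become highways independently, each with probability at most $K/N=K^{-25}$.

**Lemma 9.** With probability $1-O(1/n)$, every live pair inside a block has a chain in which every pair has a highway.

*Proof.* In one round, a wide pair gets a highway of its own with probability at least $1-1/e$, and is then its own chain. A narrow pair is not bad, and every live pair in its block has a candidate. So it gets a chain with probability at least $1/3$. The total failure probability is at most $n^4(2/3)^K$. ∎

Let $Y$ be the subgraph formed by the highways. The *head* of a highway, or of a component of $Y$, is its first vertex in the linear order. Let $F$ be the spanning subgraph of $G$ consisting of:

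- the edges of $Y$;
- the parent edge of every vertex of $S$ outside $Y$;
- the parent edge of the head of every component of $Y$.

Contract the components of $Y$ in $F$. Each nonterminal node then has exactly one outgoing parent edge, which leads to a node with an earlier first vertex. Hence every component of $F$ contains exactly one terminal.

Let $f(v)$ be the terminal in the component of $v$. The algorithm outputs this terminal partition $f$. Let $H$ be its minor.

### 4.2 Highways interfere little

Put $h(v)=D(v)e^{-\varphi(v)}$ on $S$, and $h=0$ on $T$. The function $\ln h$ is 2-Lipschitz for $\rho$. Along a forest arc inside $S$, the function $\varphi$ drops by exactly the cost of the arc. So by (1), passing from a vertex to its parent never increases $h$.

Fix $x\in S$ and a set $A$ of at most $K$ vertices within $\rho$-distance 1 of $x$. Call a vertex $u$ *low* if $h(u)<D(x)/n^2$. Terminals are low, and vertices of $A$ are not. The *trail* of a vertex $v$ follows parents from $v$ to the first low vertex. That vertex is its *foot* $\bar v$, which may be $v$ itself. Note that
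$$D(\bar v)\le e^{2L}D(x)/n^2. \tag{5}$$

The *exploration from $(x,A)$* maintains a set of *sources*, initially $A$, and a set of *discovered* highways, initially empty. A vertex is *explored* if it lies on a discovered highway, or is a non-foot vertex on the trail of a source. While some unexamined candidate contains an explored vertex, examine the first such candidate in a fixed order. If it is a highway, it is discovered and its head becomes a source.

**Lemma 10.** Fix $(x,A)$ before the highways are drawn. With probability at least $1-n^{-10}$, fewer than $10L$ highways are discovered. In that case every explored vertex and every foot is within distance $B^{O(1)}D(x)$ of $x$.

*Proof.* Consider the state after $i<10L$ discoveries. Following parents does not increase $h$, and moving along a highway multiplies it by at most $e^2$. So every explored vertex has $h\le e^{2i+2}D(x)$. It therefore has
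$$D\le\min\{e^{22L},\Phi\}\,D(x)\le B^{22}D(x).$$
By (4), each trail has weight at most $B^{O(1)}D(x)$. The same holds for each discovered highway. Every explored vertex or foot is reached from $A$ through $O(L)$ trails and highways. This gives the distance bound.

Next we cover the explored vertices by $\rho$-balls of radius 1. On the non-foot part of a trail, $D$ lies between $D(x)/n^2$ and $nD(x)$. Traverse this part towards the source. Its non-free arcs have total $\ell$-length at most $2L$, and each free arc raises $\ln D$ by exactly $\ln(1+\ell)$. Hence the sum of $\ln(1+\ell)$ over its free arcs is at most $3\ln n+2L$.

The sum of $\min\{1,\ell\}$ over all its arcs is thus $O(\ln n)$, so $O(\ln n)$ balls cover it. One ball covers a highway. Altogether $(K+10L)\cdot O(\ln n)\le K^2$ balls cover the explored vertices.

Suppose a candidate for $ab$ meets the unit ball around $z$. Both its ends are within $\rho$-distance 2 of $z$, so $g_a(z)$ and $g_b(z)$ are at least $\varphi(z)-4$. By (B) there are at most $K^{22}$ such pairs. Each pair has at most one candidate meeting the ball, because its starts are more than 4 apart.

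So at most $K^{24}$ candidates are examined up to and including a $10L$-th discovery. Given the earlier answers, each is a highway with probability at most $K^{-25}$. The probability of $10L$ discoveries is at most $(K^{24}K^{-25})^{10L}\le n^{-10}$. ∎

We use three kinds of exploration, all specified by Phase 1:

1. $A=\{x\}$, for each $x\in S$;
2. $x$ is the start of a candidate, and $A$ consists of its two ends;
3. $x$ is the first vertex of a segment, and $A$ is its set of stops.

There are $O(n^3)$ of these. With probability $1-O(1/n)$, the conclusion of Lemma 9 holds and that of Lemma 10 holds for all of them. Fix such an outcome. The remaining analysis is deterministic.

**Lemma 11.**

- **(a)** In each of these explorations, every explored vertex $u$ satisfies $f(u)=f(\bar v)$ for some source $v$.
- **(b)** Every vertex $x$ satisfies $d(x,f(x))\le B^{O(1)}D(x)$.
- **(c)** In each of these explorations, every source $v$ satisfies $d(r(v),f(\bar v))\le D(x)/n$.

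*Proof.* (a) Use induction along the linear order. If $u\notin Y$, then $u$ is a non-foot vertex of a trail. Its parent has the same $f$-value, comes earlier, and is explored or a foot.

If $u\in Y$, then every highway in its component is discovered. The head $z$ of the component is the head of one of them, so $z$ is a source, and $f(u)=f(z)$. If $z$ is low, it is its own foot. Otherwise its parent has the same $f$-value, precedes $u$, and is explored or a foot.

(b) Let $\Gamma=B^{O(1)}$ be the factor in Lemma 10. We prove $d(x,f(x))\le2\Gamma D(x)$ by induction on $D(x)$. This is trivial for terminals. For $x\in S$, apply (a) to the exploration of the first kind. It gives $f(x)=f(\bar v)$ with $d(x,\bar v)\le\Gamma D(x)$. By (5), $D(\bar v)\le D(x)/2$, so by induction $d(\bar v,f(\bar v))\le\Gamma D(x)$.

(c) We have $r(v)=r(\bar v)$. By (4), (b) and (5),
$$d(r(\bar v),f(\bar v))\le B^{O(1)}D(\bar v)\le D(x)/n.\qquad∎$$

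## 5. The distortion

Let $\alpha=C_1m$, where $C_1$ is a sufficiently large absolute constant chosen before $C_0$. We prove $d_H(s,t)\le\alpha\,d(s,t)$ by induction on $d(s,t)$.

Fix distinct terminals $s,t$ and put $\Lambda=d(s,t)$. Assume the bound for all pairs at distance less than $\Lambda$. If the fixed $s$–$t$ path has an interior terminal, we are done by induction. So assume it has none.

**Lemma 12.** Consider one of our explorations $(x,A)$ with $D(x)<n\Lambda$. Let $v_1,u_1,\dots,v_j,u_j\in A$, where $j\le K$. Suppose that for each $i<j$, the vertices $u_i$ and $v_{i+1}$ are the ends of an edge or of a highway. Then both $d_H(f(v_1),f(u_j))$ and $d_H(r(v_1),r(u_j))$ are at most
$$\sum_{i=1}^jd_H(r(v_i),r(u_i))+2\sum_{v\in A}d(x,r(v))+B^{O(1)}D(x).$$

*Proof.* Let $T'=\{f(\bar v):v\text{ is a source}\}$. Let $J$ be the graph $H[T']$ with one extra edge for each $i$. This edge joins $f(\bar v_i)$ to $f(\bar u_i)$, and its weight is their distance in $H$.

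The trails of $A$ consist of explored vertices and feet. So do the edges and highways joining $u_i$ to $v_{i+1}$. By Lemma 11(a), $f$ maps each of them to a walk in $H[T']$. Hence $f(v_1)$, $f(\bar v_1)$, $f(u_j)$ and $f(\bar u_j)$ lie in one component of $J$.

A simple path in $J$ uses each extra edge at most once. By the triangle inequality through $x$, its other edges have total weight at most $2\sum_{t'\in T'}d(x,t')$. There are fewer than $10L$ sources outside $A$, and their roots are within $B^{O(1)}D(x)$ of $x$ by Lemma 10, (4) and (5). So by Lemma 11(c), this weight is at most
$$2\sum_{v\in A}d(x,r(v))+B^{O(1)}D(x).$$

Finally, Lemma 11(c) and the induction hypothesis give $d_H(r(v),f(\bar v))\le\alpha D(x)/n$ for each source $v$. We use this at the ends of the extra edges and at the two ends of the path. The total cost is at most $(2K+2)\alpha D(x)/n\le D(x)$. ∎

**Pairs with a highway.** Suppose $ab$ has a highway from $x$ to $y$, and $d(a,b)\le B^{O(1)}\Lambda$. Then $D(x)\le L^2d(a,b)<n\Lambda$. Apply Lemma 12 to the exploration of the second kind, with $v_1=u_1=x$ and $v_2=u_2=y$. With (4), this gives
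$$d_H(t_a,t_b)\le B^{O(1)}D(x)\le B^{O(1)}d(a,b). \tag{6}$$

**Far jumps.** Now take a segment of the $s$–$t$ path, with first vertex $x$ and last vertex $y$. Then $D(x)\le\Lambda$. Consider a far jump from $v_i$ to $u_i$, with owners $a$ and $b$. By (4), $d(a,b)\le B^{O(1)}D(x)$.

If $d(a,b)<eD(x)/L^2$, the induction hypothesis gives $d_H(t_a,t_b)\le e\alpha D(x)/L^2$.

Otherwise $a\neq b$, and both $v_i$ and $u_i$ have $D\le eD(x)\le L^2d(a,b)$. So the subpath between them, suitably oriented, is a link. Thus $ab$ is a live pair inside a block, and Lemma 9 gives it a chain of at most $2L$ pairs with highways. By (6), each of these pairs costs at most $B^{O(1)}d(a,b)$ in $H$. Each gap has length at most $d(a,b)/n<\Lambda$, so by induction it costs at most $\alpha d(a,b)/n\le d(a,b)$.

In both cases,
$$d_H(r(v_i),r(u_i))\le\big(e\alpha/L^2+B^{O(1)}\big)D(x). \tag{7}$$

**A whole segment.** Apply Lemma 12 to the stops of the segment. For each of the at most $m$ near jumps, $r(v_i)=r(u_i)$, and by (4) this terminal is within $O(D(x))$ of $x$. For each of the at most $2L+1$ far jumps, use (4) and (7). We obtain
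$$d_H(f(x),f(y))\le\big(O(m)+O(\alpha/L)+B^{O(1)}\big)D(x).$$

**The whole path.** Let $uv$ be an edge of the $s$–$t$ path that lies in no segment. Its images under $f$ are equal or adjacent in $H$. By Lemma 11(b),
$$d_H(f(u),f(v))\le w(uv)+B^{O(1)}\big(D(u)+D(v)\big).$$
Each of $u,v$ is either a terminal, with $D=0$, or an end of a segment with first vertex $x$, with $D\le eD(x)$.

Summing over these edges and over the segments, and using (2), gives
$$d_H(s,t)\le\big(O(m)+O(\alpha/L)+B^{O(1)}\big)\Lambda .$$
The implied constants do not depend on $C_1$ or $C_0$. Choose $C_1\ge3$ so that the first term is at most $\alpha/3$. Then choose $C_0$ so that each of the other two is at most $\alpha/3$. This completes the induction, and the distortion is at most $\alpha=O(\ln n/\ln L)$.

**Running time.** As usual for exponential clustering, we assume arithmetic on the sampled real shifts. There are at most $n^2$ centres and $Ln$ steps. Cells, links and the families $\mathcal F(ab)$ are found by shortest-path computations.

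Whether a given sample contains a chain can be decided by breadth-first search. So polynomially many samples estimate $p(ab)$ to within $1/6$, with failure probability $2^{-n}$. Declare a narrow pair bad when its estimate is below $1/2$.

For the analysis, replace any inaccurate estimate by the exact value. This changes the run with negligible probability. In the modified run, bad pairs have $p\le2/3$ and the other narrow pairs inside a block have $p\ge1/3$, which is all that the proofs used. Phase 2 clearly takes polynomial time, and the algorithm succeeds with probability $1-O(1/n)$.

This proves Theorem 3, and with it Theorems 1 and 2. ∎

## References

1. I. Althöfer, G. Das, D. Dobkin, D. Joseph, J. Soares. On sparse spanners of weighted graphs. *Discrete Comput. Geom.*, 1993.
2. Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
3. J. L. Bentley, J. B. Saxe. Decomposable searching problems I: Static-to-dynamic transformation. *J. Algorithms*, 1980.
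4. G. Bodwin, M. Dinitz, C. Robelle. Optimal vertex fault-tolerant spanners in polynomial time. SODA 2021. arXiv:2007.08401.
5. T.-H. H. Chan, D. Xia, G. Konjevod, A. Richa. A tight lower bound for the Steiner point removal problem on trees. APPROX 2006.
6. K. Chandrasekaran, C. Chekuri, Q. Chen, W. Zhu. Improved lower bound for Steiner point removal. arXiv:2610.00177, 2026.
7. H.-C. Chang, J. Conroy, H. Le, L. Milenković, S. Solomon, C. Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. SODA 2024.
8. Y. Chen, Z. Tan. An $\tilde\Omega(\sqrt{\log|T|})$ lower bound for Steiner point removal. SODA 2024. arXiv:2310.07862.
9. Y. K. Cheung. Steiner point removal: distant terminals don't (really) bother. SODA 2018.
10. A. Filtser. Steiner point removal with distortion $O(\log k)$ using the Relaxed-Voronoi algorithm. *SIAM J. Comput.*, 2019. Preliminary version in SODA 2018.
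11. A. Gupta. Steiner points in tree metrics don't (really) help. SODA 2001.
12. B. Haeupler, D. E. Hershkowitz, Z. Tan. New structures and algorithms for length-constrained expander decompositions. FOCS 2024.
13. L. Kamma, R. Krauthgamer, H. L. Nguyễn. Cutting corners cheaply, or how to remove Steiner points. *SIAM J. Comput.*, 2015. arXiv:1304.1449.
14. R. Krauthgamer, H. L. Nguyễn, T. Zondiner. Preserving terminal distances using minors. *SIAM J. Discrete Math.*, 2014.
15. G. L. Miller, R. Peng, S. C. Xu. Parallel graph decompositions using random shifts. SPAA 2013.
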